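\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title[Positive $Q$-curvature and Ricci pinching]{Positive $Q$-curvature and pinched Ricci curvature on simply connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 53C18, 53C20, 53C25}
\keywords{$Q$-curvature, Gauss--Bonnet, Hitchin--Thorpe inequality, Ricci pinching, Gibbons--Hawking metrics}

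\begin{document}

\begin{abstract}
Among the homeomorphism types of simply connected four-manifolds permitted by the Hitchin--Thorpe and Lichnerowicz obstructions, we show that a set of asymptotic density $117/118$ is realized by manifolds of positive Yamabe type with constant positive $Q$-curvature. These manifolds in fact carry metrics whose Ricci curvature is pointwise as close to a positive constant as desired.
\end{abstract}
\maketitle

\section*{Introduction}

Uniformization of closed surfaces has an analytic part and a topological part. The first provides a metric of constant curvature in each conformal class. The second is the Gauss--Bonnet theorem, which shows that the constant is positive exactly on the sphere and the projective plane.

On a closed four-manifold $X$ the corresponding curvature is
\[
 Q=\tfrac16\left(-\Delta R+R^2-3|\ric|^2\right),
\]
and the corresponding formula is
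\begin{equation}\label{gb}
 4\pi^2\chi(X)=\int_X\left(\tfrac18|W|^2+\tfrac12Q\right)dV .
\end{equation}
Much is known about the analytic part. Generically, $Q$ can be made constant by a conformal change \cite{CY95,DM08}, and if there is a boundary, its contribution to \eqref{gb} can be moved there \cite{Ndi09}. Case, Lin, McKeown, Ndiaye and Yang \cite{CLMNY} showed that on the half-ball it can be moved on to the corner. In each of these problems the total amount of curvature is a conformal invariant. Because of the Weyl term, however, it is not a topological invariant.

This paper concerns the topological part. The four-dimensional counterpart of the spherical case is the condition
\begin{equation}\label{pos}
 R>0,\qquad \int_XQ\,dV>0 .
\end{equation}
Gursky \cite{Gur99} showed that \eqref{pos} always leads to a conformal metric of constant positive $Q$-curvature. Chang, Gursky and Yang \cite{CGY02} showed that it leads to a conformal metric of positive Ricci curvature, so the universal cover is compact. The problem of deciding which simply connected four-manifolds admit \eqref{pos} goes back to their paper.

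Two obstructions are known. Let $\tau=b^+-b^-$ be the signature. Since $48\pi^2\tau=\int(|W^+|^2-|W^-|^2)$, equation \eqref{gb} gives $\int Q\le4\pi^2(2\chi-3|\tau|)$. Together with Lichnerowicz's theorem, this shows that \eqref{pos} requires
\begin{equation}\label{nec}
 |\tau|<\tfrac23\chi,\qquad\text{and}\qquad \tau=0\ \text{ if $X$ is spin}.
\end{equation}
The first condition is the strict Hitchin--Thorpe inequality.

In the other direction, Sha and Yang \cite{SY93} found metrics of positive Ricci curvature on all connected sums of copies of $S^2\times S^2$, $\CP^2$ and $\overline{\CP}{}^2$. Examples of \eqref{pos} have been much scarcer. The classical ones form a short finite list, which includes the del Pezzo surfaces, since they are Einstein (see \cite{CLW08}), and the self-dual manifolds $2\CP^2$ and $3\CP^2$; see \cite{LNN97,CGY02}. Examples of signature zero arise from the standard desingularization of the orbifolds $S^4/\Gamma$ (compare \cite{Ozu22}). Ozuch \cite{Ozu26} has recently constructed positive Einstein metrics on infinitely many four-manifolds. We are not aware of an earlier construction that comes close to filling the region \eqref{nec}.

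We show that \eqref{nec} is very nearly sufficient, even for a much stronger property than \eqref{pos}. Call a metric \emph{$\varepsilon$-Einstein} if at every point
\[
 (3-\varepsilon)g<\ric_g<(3+\varepsilon)g .
\]

\begin{Theorem}\label{main}
Let $X$ be a closed, simply connected smooth four-manifold, with $\tau=0$ if $X$ is spin. Suppose that
\begin{equation}\label{range}
 |\tau|\le\max\left\{\tfrac35\chi,\ \tfrac{39}{59}\chi-4\right\}.
\end{equation}
Then $X$ is homeomorphic to a smooth manifold $X'$ with the following properties.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$, there is an $\varepsilon$-Einstein metric on $X'$ of volume greater than $1/(25\chi)$.
\item[(ii)] There is a metric on $X'$ which satisfies \eqref{pos} and is conformal to a metric of constant positive $Q$-curvature.
\end{enumerate}
\end{Theorem}

Note that $\frac{39}{59}=\frac{117}{118}\cdot\frac23$. By the theorems of Freedman and Donaldson \cite{Fre82,Don83}, the homeomorphism type of $X$ is determined by $\chi$, $|\tau|$ and whether $X$ is spin. So if the types satisfying \eqref{nec} are ordered by Euler characteristic, Theorem~\ref{main} realizes a set of density $117/118$. It settles the spin case completely. It also shows that no condition of Ricci pinching, however tight, can improve the constant $\frac23$ in \eqref{nec} by as much as one percent.

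We do not settle the thin wedge between \eqref{range} and \eqref{nec}, although we obtain some manifolds in it. For $b_2\le26$ the only case left undecided, up to orientation, is $13\CP^2\#2\overline{\CP}{}^2$. We also do not identify the smooth structure of $X'$, and we do not produce Einstein metrics.

The proof desingularizes $S^4/\Gamma$ by several generations of Ricci-flat orbifolds. The gluing scheme is that of Biquard \cite{Biq13}, Morteza--Viaclovsky \cite{MV20} and Ozuch \cite{Ozu22}; the last of these treats trees of bubbles and obtains pinching in $L^p$. The bubbles are cyclic quotients of Gibbons--Hawking spaces \cite{GH78}, the smooth ones being those of \c{S}uvaina and Wright \cite{Suv12,Wri12}. The idea of using bubbles of both orientations is due to Page, and was carried out for Eguchi--Hanson bubbles on the Kummer orbifold by Brendle and Kapouleas \cite{BK17}.

Two further ingredients are needed. First, Biquard found an obstruction to Einstein desingularization, in terms of the curvature at the orbifold point, and it does not vanish on $S^4/\Gamma$. We obtain pointwise pinching nonetheless, because the Weyl tensor at a point can be changed at will with an arbitrarily small change in the Ricci tensor. Second, we need bubbles which add a great deal of topology and very little to $2\chi-3\tau$. These come from a periodic chain of ten quotient singularities, each of which can be smoothed after its orientation is reversed. One period adds $59$ to $\chi$ and $39$ to $\tau$.

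Section~\ref{setsec} introduces the building blocks and computes their topology. Section~\ref{ansec} contains the gluing theorem, and Section~\ref{conssec} constructs the manifolds. Section~\ref{qsec} passes to constant $Q$-curvature, and also gives positive solutions of the fourth-order Cherrier--Escobar problem on the two halves of these manifolds.

\section{Setup}\label{setsec}

All our orbifolds are four-dimensional. They are locally modeled on cones $\bR^4/\Gamma$, where $\Gamma\subset SO(4)$ is a finite group, possibly trivial, acting freely on $S^3$. A tensor is smooth if it lifts to a smooth tensor in these charts. A bar denotes reversal of orientation, and $g_E$ is the Euclidean metric. In a chart at infinity, $f=O(|z|^s)$ means that $|\partial^if|\le C_i|z|^{s-i}$ for all $i$.

We first name the cones. For linearly independent primitive vectors $u,v\in\bZ^2$, set
\[
 \Gamma(u,v):=\left\{(e^{2\pi is},e^{2\pi it}) : su+tv\in\bZ^2\right\},
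 \qquad C(u,v):=\bC^2/\Gamma(u,v),
\]
with the complex orientation. The group has order $|\det(u,v)|$, and it acts freely on $S^3$ because $u$ and $v$ are primitive. It is unchanged by a change of basis of $\bZ^2$. Conjugating $z_1$ gives an oriented isometry
\begin{equation}\label{flip}
 \overline{C(u,v)}\cong C(-u,v).
\end{equation}
For $p\ge1$ and integers $a<b$ prime to $p$, we write
\[
 C_p(a,b):=C\bigl((p,a),(p,b)\bigr).
\]
Its group has order $p(b-a)$, and is unchanged if the same multiple of $p$ is added to $a$ and $b$.

Next we recall the Gibbons--Hawking ansatz \cite{GH78}. Fix distinct \emph{centers} $P_j\in\bR^3$ with positive integer multiplicities $m_j$, and put
\[
 r_j:=|x-P_j|,\qquad n:=\sum_jm_j,\qquad V:=\sum_j\frac{m_j}{2r_j}.
\]
Over the complement of the centers there is a circle bundle with a connection form $\eta$ such that $d\eta=*dV$. The base is simply connected, so the bundle with connection is unique up to isomorphism. Adding one point over each center gives a complete Ricci-flat orbifold $\widehat Y$ with metric
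\[
 g=V|dx|^2+V^{-1}\eta^2 .
\]
For each choice of oriented orthonormal coordinates on $\bR^3$, this metric is K\"ahler, with
\begin{equation}\label{kahler}
 \omega=V\,dx_1\wedge dx_2+dx_3\wedge\eta,\qquad J\,dx_1=dx_2,\qquad J\,dx_3=V^{-1}\eta .
\end{equation}
We orient $\widehat Y$ by $\omega^2$.

A single center of multiplicity $m$ at the origin gives the flat cone $C_1(0,m)$, with
\begin{equation}\label{hopf}
 x_1+ix_2=\frac{z_1z_2}{m},\qquad x_3=\frac{|z_1|^2-|z_2|^2}{2m},\qquad |x|=\frac{|z|^2}{2m}.
\end{equation}
Here $e^{i\theta}$ acts by $(z_1^m,z_2^m)\mapsto(e^{i\theta}z_1^m,e^{-i\theta}z_2^m)$. In general, near $P_j$ the pair $(V,\eta)$ differs from this model, with $m=m_j$, by a smooth function and a smooth one-form on $\bR^3$. Then \eqref{hopf} gives the orbifold chart at $P_j$. In particular, \emph{each $r_j$ is a smooth function on $\widehat Y$}. Near infinity, $(V,\eta)$ differs from the model with $m=n$ by $O(|x|^{-2})$. So \eqref{hopf} also gives a chart at infinity, in which $g$ and $J$ differ from constant tensors by $O(|z|^{-2})$.

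We now take quotients. The cone $C_p(a,b)$ is the quotient of $C_1(0,m)$, where $m=b-a$, by a cyclic group of order $p$. Taking $s+t=1/p$ and $as+bt=0$ shows that a generator acts by
\[
 (z_1z_2,\ z_1^m,\ z_2^m)\longmapsto(e^{2\pi i/p}z_1z_2,\ e^{2\pi ib/p}z_1^m,\ e^{-2\pi ia/p}z_2^m).
\]
Thus it covers the rotation by $2\pi/p$ about the $x_3$-axis. It acts as $e^{2\pi ia/p}$ on the fibers over the lower half of the axis, and as $e^{2\pi ib/p}$ on those over the upper half.

Suppose that the centers and multiplicities of $\widehat Y$ are invariant under this rotation. The rotation lifts to a bundle map $\sigma$ preserving $\eta$, which is unique up to the circle action. The centers divide the axis into intervals, and over each interval $\sigma$ acts as a constant. Given an integer $a$, normalize $\sigma$ so that the constant on the lowest interval is $e^{2\pi ia/p}$. Then $\sigma^p=1$. Give the lowest interval the \emph{label} $a$, and increase the label by $m$ on passing a center of multiplicity $m$.

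The one-forms comparing $\eta$ with the model connections can be chosen rotation invariant. Hence $\sigma$ agrees with a lift of the kind just computed, both near each center on the axis and near infinity. In particular, it acts as $e^{2\pi ia'/p}$ over an interval with label $a'$. If all labels are prime to $p$, then $\langle\sigma\rangle$ acts freely away from the centers.

We call $Y:=\widehat Y/\langle\sigma\rangle$ a \emph{block} if all labels are prime to $p$ and all centers lie in one plane through the origin. The images of the centers are its \emph{vertices}. The preceding discussion identifies the oriented cones of a block:
\begin{itemize}
\item at infinity, the cone is $C_p(a,a+n)$;
\item at a center on the axis, between labels $a'$ and $b'$, it is $C_p(a',b')$;
\item at an orbit of centers of multiplicity $m$ off the axis, it is $C_1(0,m)$.
\end{itemize}
Let $Y^\circ$ be the compact manifold obtained by truncating the end of $Y$ and deleting small neighborhoods of the vertices.

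We define \emph{fillings} of oriented cones recursively. The ball is a filling of $\bR^4$. If $Y$ is a block and $F_1,\dots,F_s$ are fillings of the cones at its vertices, then
\begin{equation}\label{fill}
 F=Y^\circ\cup F_1\cup\dots\cup F_s
\end{equation}
is a filling of its cone at infinity. Finally, if $F$ fills $C$, then $\overline F$ fills $\overline C$. Cones are always identified by oriented isometries. A filling is a compact oriented manifold bounded by the link of the cone. We define its \emph{weight} by
\[
 \wt(F):=\bigl(b^+(F),\ b^-(F)+1\bigr).
\]

\begin{lemma}\label{toplem}
Let $F$ be as in \eqref{fill}.
\begin{enumerate}
\item[(a)] $\wt(F)=\wt(F_1)+\dots+\wt(F_s)$.
\item[(b)] The map $\pi_1(\partial F)\to\pi_1(F)$ is onto.
\item[(c)] If some $F_i$ is simply connected and its vertex comes from a center fixed by $\sigma$, then $F$ is simply connected.
\end{enumerate}
\end{lemma}

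\begin{proof}
The space $\widehat Y$ retracts onto the two-spheres lying over a tree of arcs joining the centers. This identifies $H_2(\widehat Y;\bQ)$, equivariantly, with the space of sums $\sum c_jP_j$ such that $\sum c_j=0$. The intersection form is $-\sum c_j^2/m_j$. Taking invariants, we see that $H_2(Y;\bQ)$ is negative definite of rank $s-1$. All links are rational homology spheres, so the rational intersection form of $F$ is the direct sum of those of $Y$ and the $F_i$. This proves (a).

The preimage of $Y^\circ$ in $\widehat Y$ is a circle bundle over a simply connected base, so its fundamental group is generated by a fiber. Hence any boundary component of $Y^\circ$ with connected preimage carries all of $\pi_1(Y^\circ)$. This applies to the outer boundary and to the link of a fixed center. By induction each $F_i$ satisfies (b), so van Kampen's theorem shows that $\pi_1(Y^\circ)\to\pi_1(F)$ is onto. Both (b) and (c) follow.
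\end{proof}

For example, let $a$ be prime to $p$, and place $d$ orbits of centers of multiplicity one in the plane $x_3=0$, away from the origin. The block is smooth, and filling its vertices with balls gives the \emph{standard filling} of $C_p(a,a+dp)$. It has $b^+=0$ and $b^-=d-1$. When $p=1$ it is simply connected and hyperk\"ahler, and hence spin. These are the spaces of \cite{Suv12,Wri12}, and the cones are the cyclic singularities of class T of \cite{KSB88}.

\section{Analysis on the blocks}\label{ansec}

We show in this section that blocks can be glued into an $\varepsilon$-Einstein orbifold without increasing $\varepsilon$. We begin by giving each block a positive Einstein constant to first order. This is where we use that the centers are coplanar. Let $\ric'_g$ denote the linearization of the Ricci tensor at $g$.

\begin{proposition}\label{linprop}
On every block $(Y,g_Y)$ there is a smooth symmetric two-tensor $h$ such that
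\[
 \ric'_{g_Y}(h)=3g_Y,\qquad h=H+O(1)\ \text{ at infinity},
\]
where the coefficients of $H$ are homogeneous quadratic polynomials on $\bR^4$.
\end{proposition}

\begin{proof}
The equation is linear, and $\sigma$ acts linearly in the chart at infinity. So it suffices to find $h$ on $\widehat Y$ and then average over $\langle\sigma\rangle$. Rotate the coordinates of $\bR^3$ so that the centers lie in $\{x_3=0\}$, and use the K\"ahler structure \eqref{kahler} of the new coordinates. Write $\Delta_0$ for the Laplacian of $\bR^3$. On functions of $x$ we have $\Delta_g=V^{-1}\Delta_0$.

Put $\phi:=\frac12\sum m_jr_j$. Then $\partial_3\phi=x_3V$ and $\Delta_0\phi=2V$. Therefore
\[
 Jd\phi=\partial_1\phi\,dx_2-\partial_2\phi\,dx_1+x_3\eta,
 \qquad
 \partial_1^2\phi+\partial_2^2\phi=V-x_3\partial_3V .
\]
Differentiating, we find
\[
 dJd\phi=V\,dx_1\wedge dx_2-x_3\,{*dV}+dx_3\wedge\eta+x_3\,d\eta=\omega .
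\]

Next let $c_{ij}:=|P_i-P_j|$. From $2r_ir_j\langle\nabla r_i,\nabla r_j\rangle=r_i^2+r_j^2-c_{ij}^2$ we obtain
\[
 \Delta_0(r_ir_j)=3\left(\frac{r_i}{r_j}+\frac{r_j}{r_i}\right)-\frac{c_{ij}^2}{r_ir_j},
 \qquad
 \Delta_0\log(r_i+r_j+c_{ij})=\frac1{r_ir_j}.
\]
(The second identity is Fock's, from post-Newtonian gravity.) Define
\[
 \psi:=-\frac14\sum_{i,j}m_im_j\,r_ir_j-\frac14\sum_{i\ne j}m_im_j\,c_{ij}^2\log(r_i+r_j+c_{ij}).
\]
This function is smooth on $\widehat Y$, and
\[
 \Delta_0\psi=-\frac32\sum_{i,j}m_im_j\frac{r_i}{r_j}=-6V\phi .
\]
Thus $\Delta_g\psi=-6\phi$.

On any compact set, $\omega_t:=\omega+t\,dJd\psi$ is a K\"ahler form for small $t$. Let $h$ be the derivative at $t=0$ of the corresponding metrics. Since $\omega$ is Ricci-flat, the Ricci form of $\omega_t$ is $-\frac12dJd\log(\omega_t^2/\omega^2)$. Its derivative at $t=0$ is
\[
 -\tfrac12dJd\,\Delta_g\psi=3\,dJd\phi=3\omega .
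\]
Hence $\ric'_g(h)=3g$. At infinity, \eqref{hopf} gives
\[
 \psi=-\tfrac14n^2|x|^2+O(|x|)=-\tfrac1{16}|z|^4+O(|z|^2).
\]
Since $J$ is constant up to $O(|z|^{-2})$, the expansion of $h$ follows.
\end{proof}

The metric $g_E+H$ need not have the same Weyl tensor at the origin as the orbifold into which the block is to be glued. The next lemma removes this difficulty.

\begin{lemma}\label{loglem}
Let $g_0$ and $g_1$ be smooth $\Gamma$-invariant metrics near $0\in\bR^4$. Suppose that at the origin both agree with $g_E$ to first order and both are $\varepsilon$-Einstein. Then for all small $\delta>0$ there is a smooth $\Gamma$-invariant metric which equals $g_1$ near the origin, equals $g_0$ for $|z|\ge\delta$, and is $\varepsilon$-Einstein for $|z|\le\delta$.
\end{lemma}

\begin{proof}
Fix a smooth $\zeta_0\colon\bR\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
\[
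 \zeta(z):=\zeta_0\bigl(\delta\log(\delta/|z|)\bigr),\qquad g:=g_0+\zeta(g_1-g_0).
\]
Then $|z||\partial\zeta|+|z|^2|\partial^2\zeta|\le C\delta$, while $g_1-g_0$ vanishes to second order at the origin. On $\{|z|\le\delta\}$ we therefore have
\[
 |g-g_E|+|\partial g|+\bigl|\partial^2g-(1-\zeta)\,\partial^2g_0(0)-\zeta\,\partial^2g_1(0)\bigr|\le C\delta .
\]
The Ricci tensor is linear in the second derivatives of the metric, so
\[
 \bigl|\ric_g-(1-\zeta)\ric_{g_0}(0)-\zeta\ric_{g_1}(0)\bigr|\le C\delta .
\]
The eigenvalues of all convex combinations of $\ric_{g_0}(0)$ and $\ric_{g_1}(0)$ lie in a fixed compact subinterval of $(3-\varepsilon,3+\varepsilon)$. The claim follows.
\end{proof}

\begin{proposition}\label{glueprop}
Let $(Z,g)$ be a compact $\varepsilon$-Einstein orbifold and $o$ an interior point. Let $Y$ be a block, and fix an isometry between its cone at infinity and the cone of $Z$ at $o$. Then the orbifold obtained by replacing a neighborhood of $o$ with the truncation of $Y$ has an $\varepsilon$-Einstein metric. This metric can be taken equal to $g$ outside an arbitrarily small neighborhood of $o$, with arbitrarily small change in volume.
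\end{proposition}

\begin{proof}
Take $h$ and $H$ from Proposition~\ref{linprop}. Letting $|z|\to\infty$ in $\ric'_{g_Y}(h)=3g_Y$ gives $\ric'_{g_E}(H)=3g_E$. So $g_E+H$ has Ricci tensor $3g_E$ at the origin. By Lemma~\ref{loglem}, applied in normal coordinates at $o$, we may assume that $g=g_E+H$ on a ball $\{|z|\le\delta_0\}$.

Let $\rho\ge1$ be a smooth function on $Y$ which equals $|z|$ near infinity. Then $|\nabla^ih|\le C\rho^{2-i}$ for $i\le2$, and $|\Rm_{g_Y}|\le C\rho^{-2}$. For $0<t\ll\delta<\delta_0/2$, consider
\[
 g_t:=t^2(g_Y+t^2h)\qquad\text{on }\{t\rho\le2\delta\}\subset Y .
\]
Here $t^2|h|\le C\delta^2$, so $g_t$ is a metric when $\delta$ is small. The Ricci tensor is scale invariant, and Taylor's formula gives
\[
 \bigl|\ric_{g_t}-3t^2g_Y\bigr|_{g_Y}\le Ct^4\left(|h||\nabla^2h|+|\nabla h|^2+|\Rm||h|^2\right)\le Ct^4\rho^2 .
\]
Also $|g_t-t^2g_Y|_{g_Y}\le Ct^4\rho^2$. Hence
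\[
 \bigl|\ric_{g_t}-3g_t\bigr|_{g_t}\le Ct^2\rho^2\le4C\delta^2,
\]
with $C$ independent of $t$ and $\delta$. Fix $\delta$ so small that this is less than $\varepsilon$.

Multiplication of the coordinate at infinity by $t$ identifies $\{\delta\le t\rho\le2\delta\}\subset Y$ with $\{\delta\le|z|\le2\delta\}\subset Z$. Under this identification, $g_t\to g_E+H=g$ in $C^2$ as $t\to0$. Join $g_t$ to $g$ on this annulus by a cutoff function independent of $t$. The result also converges to $g$ in $C^2$ on the annulus, so it is $\varepsilon$-Einstein for small $t$. The inserted region has volume at most $C\delta^4$.
\end{proof}

The orientation of $Y$ played no part in this argument, so we may apply it to any filling.

\begin{theorem}\label{gluethm}
Let $F$ and $F'$ be fillings of $\bR^4/\Gamma$, and let $X=F\cup\overline{F'}$. For every $\varepsilon>0$, there are $\varepsilon$-Einstein metrics on $X$ with volume arbitrarily close to $8\pi^2/(3|\Gamma|)$. Moreover,
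\[
 b^\pm(X)=b^\pm(F)+b^\mp(F'),
\]
and $X$ is simply connected if $F$ or $F'$ is.
\end{theorem}

\begin{proof}
The round orbifold $S^4/\Gamma$ has $\ric=3g$ and volume $8\pi^2/(3|\Gamma|)$. Its cones at the two poles are $\bR^4/\Gamma$ and $\overline{\bR^4/\Gamma}$. Apply Proposition~\ref{glueprop} once for each of the finitely many blocks of $F$ and $\overline{F'}$, starting with the outermost. The Betti numbers add because $S^3/\Gamma$ is a rational homology sphere. The last claim follows from Lemma~\ref{toplem}(b) and van Kampen's theorem.
\end{proof}

\section{Construction}\label{conssec}

Two standard fillings give a manifold of signature zero. To obtain large signature, we look for cones which have a standard filling after their orientation is reversed. Given $C_p(a,b)$, set
\[
 \ell:=\gcd(2p,a+b),\qquad d:=\frac{\ell^2}{p(b-a)} .
\]
We call the cone \emph{reversible} if $d$ is an integer.

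\begin{lemma}\label{revlem}
A reversible cone has a filling of weight $(d-1,1)$. This filling is simply connected if $d=\ell$.
\end{lemma}

\begin{proof}
Let $u=(p,a)$ and $v=(p,b)$. Then $u+v=\ell w$ with $w$ primitive, and
\[
 q:=|\det(v,w)|=\frac{p(b-a)}{\ell}=\frac\ell d .
\]
Choose a basis of $\bZ^2$ in which $w=(0,1)$ and $v=(q,b')$. Then $b'$ is prime to $q$, and $-u=v-\ell w=(q,b'-dq)$. By \eqref{flip},
\[
 \overline{C_p(a,b)}\cong C_q(b'-dq,b').
\]
Take the standard filling of the right-hand side and reverse its orientation. The result has $b^+=d-1$ and $b^-=0$, and it is simply connected if $q=1$.
\end{proof}

The cones $C_1(0,m)$ with $m=1,2,4$ are reversible, with $d=1,2,1$ respectively. We denote the resulting fillings by $E_m$, so that $E_1$ is the ball and
\[
 \wt(E_1)=(0,1),\qquad\wt(E_2)=(1,1),\qquad\wt(E_4)=(0,1).
\]

Our main examples come from Table~\ref{tab}. It lists sequences $a_0<\dots<a_\beta$ of integers prime to $p$ such that every cone $C_p(a_{i-1},a_i)$ is reversible and $e:=(a_\beta-a_0)/p$ is an integer. The last column records $\beta$ and
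\[
 \alpha:=e+\sum_{i=1}^\beta(d_i-1).
\]
In each case $d_i=\ell_i$ for some $i$. Only the case $p=25$ is needed for Theorem~\ref{main}. Its labels are the consecutive integers congruent to $\pm2$ modulo $5$.

\begin{table}[ht]
\caption{Chains of reversible cones}\label{tab}
\begin{tabular}{|c|c|l|c|}
\hline
$p$ & & & $(\alpha,\beta)$\\ \hline\hline
 & $a_i$ & $-1,1,3$ & \\
$4$ & $\ell_i$ & $8,4$ & $(9,2)$\\
 & $d_i$ & $8,2$ & \\ \hline
 & $a_i$ & $-1,1,3,5,7$ & \\
$8$ & $\ell_i$ & $16,4,8,4$ & $(19,4)$\\
 & $d_i$ & $16,1,4,1$ & \\ \hline
 & $a_i$ & $-1,1,5,7,11,13,17$ & \\
$9$ & $\ell_i$ & $18,6,6,18,6,6$ & $(29,6)$\\
 & $d_i$ & $18,1,2,9,2,1$ & \\ \hline
 & $a_i$ & $-2,2,3,7,8,12,13,17,18,22,23$ & \\
$25$ & $\ell_i$ & $50,5,10,5,10,25,10,5,10,5$ & $(49,10)$\\
 & $d_i$ & $25,1,1,1,1,25,1,1,1,1$ & \\ \hline
\end{tabular}
\end{table}

\begin{proposition}\label{semiprop}
Let $(\alpha,\beta)$ be one of the pairs in Table~\ref{tab}, and let $j,n_1,n_2,n_4$ be nonnegative integers, not all zero. Then there is a simply connected manifold $X$ of the form in Theorem~\ref{gluethm} with
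\begin{equation}\label{semi}
 (b^++1,\ b^-+1)=j(\alpha,\beta)+n_1(1,1)+n_2(3,1)+n_4(4,1)
\end{equation}
and $|\Gamma|\le625\chi(X)$.
\end{proposition}

\begin{proof}
Put $N:=je+n_1+2n_2+4n_4$, and suppose first that $j\ge1$. Extend the labels by $a_{i+\beta}=a_i+ep$, and form the block whose centers all lie on the axis and whose labels are $a_0,\dots,a_{j\beta}$. Its cones at the vertices are those in the table, each repeated $j$ times. Fill them by Lemma~\ref{revlem}. By Lemma~\ref{toplem}, this gives a simply connected filling $G$ of $C_p(a_0,a_0+jep)$ with
\[
 \wt(G)=j(\alpha-e,\beta).
\]

Now form a second block, with the same $p$ and lowest label $a_0$, whose centers lie in the plane $x_3=0$. It has one center of multiplicity $jep$ at the origin, and $n_m$ orbits of multiplicity $m$ away from the origin for $m=1,2,4$. Fill the vertex at the origin with $G$ and the others with copies of $E_m$. We obtain a filling $F$ of $C_p(a_0,a_0+Np)$. By Lemma~\ref{toplem} it is simply connected, and
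\begin{equation}\label{wtF}
 \wt(F)=\bigl(j(\alpha-e)+n_2,\ j\beta+n_1+n_2+n_4\bigr).
\end{equation}
Let $F'$ be the standard filling of the same cone. It has $b^+=0$ and $b^-=N-1$. So $X=F\cup\overline{F'}$ is simply connected and satisfies
\[
 (b^++1,\ b^-+1)=\wt(F)+(N,0),
\]
which is \eqref{semi}.

If $j=0$, use only the second block, with $p=1$ and with no center at the origin. Then \eqref{wtF} still holds, and $X$ is simply connected because $F'$ is. In both cases $|\Gamma|=p^2N$ and $N\le b^++1\le\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Orient $X$ so that $\tau\ge0$, and put $L:=b^-+1=\frac12(\chi-\tau)$. If $(b^+,b^-)=(1,0)$, take $X'=\CP^2$ with the Fubini--Study metric. Otherwise, by \cite{Fre82,Don83}, it suffices to find a simply connected $X'=F\cup\overline{F'}$ which has the same $b^\pm$ as $X$, is spin exactly when $X$ is, and has $|\Gamma|\le625\chi$. Theorem~\ref{gluethm} then gives the metrics, and the volume bound holds because $8\pi^2/(3\cdot625)>1/25$. Any such $X'$ has positive scalar curvature, so it is automatically not spin when $\tau\ne0$.

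\emph{The case $\tau\ge2$.} We use Proposition~\ref{semiprop} with $(\alpha,\beta)=(49,10)$. We must solve
\[
 \tau=39j+2n_2+3n_4,\qquad L=10j+n_1+n_2+n_4
\]
in nonnegative integers. Every nonnegative integer $t\ne1$ can be written as $2n_2+3n_4$ with $n_2+n_4=\lceil t/3\rceil$. So it is enough to write $\tau=39j+t$ with $j,t\ge0$, $t\ne1$ and
\[
 n_1:=L-10j-\lceil t/3\rceil\ge0 .
\]
If $\tau\le\frac35\chi$, then $\tau\le3L$, and we take $j=0$. If $\tau\le\frac{39}{59}\chi-4$, then $39L\ge10\tau+118$. In this case choose $t\in\{0,2,3,\dots,38,40\}$. Then
\[
 n_1\ge\frac{10t+118}{39}-\frac{t+2}3=\frac{92-3t}{39}>-1,
\]
and $n_1\ge0$ because it is an integer.

In the remaining cases the outermost blocks have $p=1$ and collinear centers, and $|\Gamma|\le L+3$.

\emph{The case $\tau=1$.} Here $L\ge2$. Let $F$ be built from a block whose vertices are filled by one $E_4$ and $L-2$ copies of $E_1$. Let $F'$ be built in the same way from one $E_2$ and $L$ copies of $E_1$. Both fill $C_1(0,L+2)$, and $F'$ is simply connected. Their weights are $(0,L-1)$ and $(1,L+1)$. Hence $b^+(X')=L$ and $b^-(X')=L-1$.

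\emph{The case $\tau=0$, with $X$ spin.} Take the double of the standard filling of $C_1(0,L)$. It is simply connected and spin, with $b^\pm=L-1$.

\emph{The case $\tau=0$, with $X$ not spin.} Again $L\ge2$. Let $E_5$ be the filling of $C_1(0,5)$ built from one $E_4$ and one $E_1$. It is simply connected and has weight $(0,2)$. We claim that it is not spin. Its boundary has fundamental group $\bZ_5$, and so has only one spin structure. If $E_5$ were spin, its union with the reversed standard filling of $C_1(0,5)$ would be a closed spin manifold of signature $3$, contrary to Rokhlin's theorem.

Now let $F$ be built from one $E_5$ and $L-2$ copies of $E_1$. It is simply connected, has weight $(0,L)$, and is not spin because it contains $E_5$. Its double is the required manifold.
\end{proof}

\begin{remark}
Proposition~\ref{semiprop} reaches some manifolds outside \eqref{range}. Taking $j=1$ and $n_1=n_2=n_4=0$ gives $(b^+,b^-)=(8,1)$, $(18,3)$, $(28,5)$ and $(48,9)$. Each has $2\chi-3\tau=1$, the least value allowed by \eqref{nec}. For $b_2\le26$ and $\tau\ge0$, the pairs with $\frac35\chi<\tau<\frac23\chi$ are
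\begin{gather*}
 (8,1),\ (12,2),\ (13,2),\ (16,3),\ (17,3),\\
 (18,3),\ (20,4),\ (21,4),\ (22,4).
\end{gather*}
All except $(13,2)$ are given by \eqref{semi} with $p=4$ or $p=8$ and $n_1=n_2=0$.

On the other hand, Table~\ref{tab} cannot be continued to larger $p$. Suppose $C_p(a,b)$ is reversible, and let $m=b-a$. Then $\gcd(m,\ell)$ divides $\gcd(2p,2a)=2$, and $m$ divides $\ell^2$. So $m\in\{1,2,4\}$, and $m=4$ forces $p$ to be odd. If $C_p(b,c)$ is also reversible, then $p$ divides $(a+b)^2$ and $(b+c)^2$, and hence $(c-a)^2$. These conditions give $p\le25$. Closing the remaining wedge thus seems to require either different building blocks or a new obstruction.
\end{remark}

\section{Constant $Q$- and $T$-curvature}\label{qsec}

Let $P_4$ be the Paneitz operator, and let $T$ and $P_3$ be the Chang--Qing boundary curvature and operator, normalized as in \cite{CLMNY}. We use the following three results.
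\begin{itemize}
\item If a closed four-manifold satisfies \eqref{pos}, then $P_4\ge0$ and its kernel consists of the constants. Moreover, $\int Q<16\pi^2$ unless the manifold is conformal to the round sphere \cite{Gur99}.
\item If $P_4\ge0$ with kernel the constants and $\int Q<16\pi^2$, then there is a conformal metric of constant $Q$-curvature \cite{CY95}.
\item On a compact four-manifold with boundary, suppose that only constants solve $P_4u=0$ and $P_3u=0$ with vanishing normal derivative. Suppose also that $\kappa:=\frac12\int Q+\oint T$ is not a positive integer multiple of $4\pi^2$. Then there is a conformal metric with $Q=0$, constant $T$ and minimal boundary \cite{Ndi09}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Take an $\varepsilon$-Einstein metric on $X'$ with $\varepsilon\le1$, and let $E$ be its tracefree Ricci tensor. Then $R>8$ and $|E|^2<4$, so
\[
 6\int_{X'}Q\,dV=\int_{X'}\left(\tfrac14R^2-3|E|^2\right)dV>0 .
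\]
Thus \eqref{pos} holds. Either the class is that of the round sphere, or the first two results above apply. In both cases it contains a metric of constant $Q$-curvature. The constant is positive because $\int Q$ is conformally invariant.
\end{proof}

The same argument applies to every manifold in Proposition~\ref{semiprop}. On each half of such a manifold, the curvature can instead be moved to the boundary.

\begin{proposition}
Let $F$ be a filling of $\bR^4/\Gamma$ with $\Gamma$ nontrivial. For every $\varepsilon>0$, there is an $\varepsilon$-Einstein metric on $F$ which is conformal to a metric with $Q=0$, constant positive $T$ and totally geodesic boundary.
\end{proposition}

\begin{proof}
We may assume that $\varepsilon$ is small. Apply Proposition~\ref{glueprop} repeatedly, starting from the quotient $S^4_+/\Gamma$ of the round hemisphere. The resulting $\varepsilon$-Einstein metric on $F$ is round near the boundary, which is totally geodesic and has $T=0$. The invariant $\kappa$ is as close as we wish to $3\vol(S^4_+/\Gamma)=4\pi^2/|\Gamma|$. In particular, $0<\kappa<4\pi^2$.

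The doubled metric is smooth and satisfies \eqref{pos}. Suppose that $P_4u=0$ and $P_3u=0$, with vanishing normal derivative. The first and third normal derivatives of $u$ then vanish on the boundary. So the even extension of $u$ is a $C^4$ function in the kernel of $P_4$ on the double, and it is therefore constant.

The third result above now gives a conformal metric with $Q=0$, constant $T$ and minimal boundary. The constant is positive since $\kappa>0$. Umbilicity is conformally invariant, so the boundary is totally geodesic.
\end{proof}

\end{document}
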